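\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}[1]{\{0,1\}^{#1}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}
\title{Quantum Attacks on Optimal Randomness Extractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a randomness extractor need not be quantum-proof, even with much weaker parameters. There are extractors with optimal seed length and entropy loss which work for $n$-bit sources of min-entropy $O(\log n)$, and which fail completely against finite dimensional side information at conditional min-entropy $0.99n$. We also show that random functions fail against side information in a group von Neumann algebra, and we determine up to logarithmic factors the entropy deficiency that all optimal extractors tolerate over semifinite von Neumann algebras. The arguments treat conditional min-entropy as a vector-valued $L_1$-norm.
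\end{abstract}
\maketitle

\section{Introduction}

Randomness extractors, introduced by Nisan and Zuckerman \cite{NZ}, use a short uniform seed to turn a weakly random source into almost uniform bits. In cryptography they remove whatever an adversary knows about a key. For this purpose the output must look uniform even to an adversary who keeps her information in a quantum memory. It is therefore a basic question how much of the classical security of an extractor survives quantum side information.

An $n$-bit \emph{source} with side information $E$ is a family $\rho=(\rho_x)_{x\in\bits n}$ of positive matrices of total trace $1$. Its conditional min-entropy is
\begin{equation}\label{hmin}
H_{min}(X|E)_\rho=-\log\inf\{\tau(\sigma)\mid \rho_x\le\sigma\text{ for all }x\},
\end{equation}
where $\tau$ is the trace and $\log$ has base $2$. The error of a function $F:\bits n\times\bits d\to\bits m$ on $\rho$ is
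\begin{equation}\label{err}
\err(F,\rho)=\E_y\,\frac12\sum_z\Big\|\sum_{x:F(x,y)=z}\rho_x-2^{-m}\sum_x\rho_x\Big\|_1 .
\end{equation}
One calls $F$ a (strong) \emph{$(k,\eps)$-extractor} if its error is at most $\eps$ on all scalar sources of min-entropy at least $k$. It is a \emph{quantum-proof} $(k,\eps)$-extractor if the same holds for matrices of every size. The best possible classical parameters are
\begin{equation}\label{opt}
d=\log(n-k)+2\log(1/\eps)+O(1),\qquad k=m+2\log(1/\eps)+O(1),
\end{equation}
and a random function attains them \cite{RT}. Some constructions, such as universal hashing \cite{RK} and Trevisan's extractor \cite{DPVR}, are known to be quantum-proof. For arbitrary extractors, Berta, Fawzi and Scholz proved the following, extending the one-bit case of K\"onig and Terhal \cite{KT}.

\medskip
\noindent{\bf Theorem (\cite{BFS15,BFS17}).} \emph{Every $(k,\eps)$-extractor is quantum-proof with each of the parameter pairs}
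\[\big(k+\log(2/\eps),\,O(2^{m/2}\sqrt\eps)\big)\qquad\text{and}\qquad\big(k+1,\,O(2^{n-k}\eps)\big).\]

These papers leave open whether the exponential factors can be avoided. For example, is every extractor quantum-proof at entropy $O(k+\log(1/\eps))$ with error $O(m\sqrt\eps)$? They also leave open whether a random function with the parameters \eqref{opt} is quantum-proof. The closest negative result is due to Gavinsky, Kempe, Kerenidis, Raz and de Wolf \cite{GKKRW}, who found an extractor with $k=n-\Theta(\sqrt n)$ that is broken by $O(\log n)$ qubits. Since $k$ is almost $n$ in that example, it is compatible with a general theorem that increases $k$ by a constant factor.

In this work we show that no such general theorem exists. We write min-entropy as a norm, as do Ganesan, Gao, Pandey and Plosker \cite{GGPP}. They study quantum majorization by identifying $H_{min}$ over a semifinite von Neumann algebra $\M$ with a vector-valued $L_1$-norm of Pisier \cite{Pis}, and then separating convex sets on the dual side. (An operator space formulation of extractors was given earlier in \cite{BFS17}.) For us the norm is that of $L_1(\M,\ell_\infty)$. It cannot increase under any relabelling of the classical system, so a quantum attack survives when we keep only a very sparse random set of inputs. On the dual side there are few classical tests, and the same restriction greatly improves the extractor. This leads to our main theorem.

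\begin{theorem}[cf.\ Theorem \ref{main}]\label{A}
Let $n,m,t$ be positive integers with $500(t+\log n)\le m\le n/2$, and put
\begin{equation}\label{par}
\eps=2^{-t},\qquad d=\lceil\log n\rceil+2t+2,\qquad k=m+2t+2 .
\end{equation}
There is a $(k,\eps)$-extractor $F:\bits n\times\bits d\to\bits m$ whose error is at least $1-\eps$ on a uniform source with
$O\big(n\sqrt{t/m}\,\log(m/t)\big)$
qubits of side information.
\end{theorem}

The parameters \eqref{par} are optimal up to additive constants. If $t$ is a small constant multiple of $m$, the classical error is $2^{-\Omega(m)}$, while the quantum error is close to $1$ at conditional min-entropy $0.99n$. Thus an exponential factor in $m$ is necessary, even if the entropy threshold is raised from $k=O(\log n)$ to $0.99n$.

Definitions \eqref{hmin} and \eqref{err} make sense when the $\rho_x$ belong to $L_1(\M)$, and universal hashing remains secure in that generality \cite{BFuS}. In this setting we can also answer the question about random functions.

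\begin{theorem}[cf.\ Corollary \ref{random}]\label{B}
Let $10\le m\le n$ and $1\le d\le m/2$. With probability at least $1-2^{-n}$, a uniformly random $F:\bits n\times\bits d\to\bits m$ has error at least $0.99$ on a source over a finite von Neumann algebra with
\[H_{min}(X|E)\ge n-O\big((nd/m)^2\big).\]
\end{theorem}

For $m=\Omega(n)$ and $d=O(\log n)$, this adversary removes only $O(\log^2n)$ bits of entropy. Her algebra is infinite dimensional, and we do not settle the question about random functions for finite dimensional side information (see Remark \ref{embed}).

We also prove a converse. For fixed $\eps$, every extractor with the parameters \eqref{par} tolerates an entropy deficiency $n-H_{min}$ of order $n/m$ over any semifinite von Neumann algebra. This is sharp up to a factor $\log^2m$. For matrix algebras our bounds place the threshold between $n/m$ and $n\log m/\sqrt m$, up to constants.

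The rest of the paper is arranged in four sections. Section \ref{prelim} collects the facts about min-entropy that we need. Section \ref{matrix} gives a transfer principle and proves Theorem \ref{A}. Section \ref{groups} proves Theorem \ref{B} using small cancellation groups. Section \ref{threshold} contains the converse and its sharpness.

\section{Min-entropy Preliminaries}\label{prelim}

Throughout, $(\M,\tau)$ is a von Neumann algebra with a normal faithful semifinite trace. Matrix algebras carry the unnormalized trace. Averages over finite sets are uniform, and entropy thresholds $k$ are integers. For a finite family $\omega=(\omega_x)_{x\in X}$ of positive elements of $L_1(\M)$, one has
\begin{equation}\label{norm}
\|\omega\|_{L_1(\M,\ell_\infty)}=\inf\{\tau(\sigma)\mid\omega_x\le\sigma\text{ for all }x\}.
\end{equation}
If $\M$ is injective, this is the operator space projective norm of $L_1(\M)\widehat\otimes\ell_\infty(X)$; see \cite[Lemma 3.2 and Theorem 3.5]{GGPP}. The reader may take \eqref{norm} as the definition.

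We call $\omega$ an \emph{encoding} of $X$ if each $\omega_x$ is a density operator. Its \emph{leakage} is $\Lambda(\omega)=\log\|\omega\|_{L_1(\M,\ell_\infty)}$.

\begin{lemma}\label{leak}
Let $\omega$ be an encoding of $X$.
\begin{enumerate}
\item[i)] If $X=\bits n$, the source $2^{-n}\omega$ has conditional min-entropy $n-\Lambda(\omega)$.
\item[ii)] For every map $c:X'\to X$, the encoding $\omega\circ c=(\omega_{c(x')})_{x'}$ has leakage at most $\Lambda(\omega)$.
\item[iii)] For another encoding $\omega'$, the encoding $(\omega_x\otimes\omega'_{x'})_{x,x'}$ has leakage at most $\Lambda(\omega)+\Lambda(\omega')$.
\item[iv)] If $\omega_x\le1$ for all $x$, then $\Lambda(\omega)\le\log\tau(1)$. In particular, an encoding into $q$ qubits has leakage at most $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part i) is homogeneity. If $\sigma$ and $\sigma'$ dominate $\omega$ and $\omega'$, then the families in ii), iii) and iv) are dominated by $\sigma$, $\sigma\otimes\sigma'$ and $1$ respectively.
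\end{proof}

We next describe the dual side. Let $F:X\times Y\to Z$ be a map of finite sets. The \emph{bias} of $g:Y\times Z\to[0,1]$ at $x$ is
\[b^F_g(x)=\E_y\,g(y,F(x,y))-\E_{y,z}\,g(y,z).\]
A \emph{test} is a family $T=(T_{y,z})$ in $\M$ with $0\le T_{y,z}\le1$. For fixed $y$, the self-adjoint operators in \eqref{err} have traces adding up to zero. Half the sum of their norms is therefore the total trace of their positive parts. Writing $\rho_x=p_x\omega_x$ with density operators $\omega_x$, we obtain
\begin{equation}\label{dual}
\err(F,\rho)=\sup_T\sum_xp_x\,b^F_{g_x}(x),\qquad g_x(y,z)=\tau(\omega_xT_{y,z}).
\end{equation}
The scalar case is the familiar relation between extractors and samplers \cite{Zuc}.

\begin{lemma}\label{sampler}
Let $2^k\le|X|$. Then $F$ is a $(k,\eps)$-extractor if and only if $\E_{x\in S}\,b_g^F(x)\le\eps$ for all sets $S$ of size $2^k$ and all $\{0,1\}$-valued $g$. In that case, for each $[0,1]$-valued $g$, fewer than $2^k$ points satisfy $b^F_g(x)>\eps$.
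\end{lemma}
\begin{proof}
In the scalar case the sum in \eqref{dual} is bilinear in $p$ and $g$. The extreme points of the set of distributions with $p\le2^{-k}$ are uniform on sets of size $2^k$, and the extreme tests are $\{0,1\}$-valued. For the last assertion, $2^k$ points of bias greater than $\eps$ would form a violating set $S$.
\end{proof}

All our attacks have the following form.

\begin{defi}
An encoding $\omega$ \emph{certifies $F$ with error $\alpha$} if there is a test $T$ such that, for all $x$ and $y$,
\[\tau(\omega_xT_{y,F(x,y)})\ge1-\alpha\qquad\text{and}\qquad\E_z\,\tau(\omega_xT_{y,z})\le\alpha .\]
\end{defi}

By \eqref{dual}, this implies
\begin{equation}\label{attack}
\err(F,|X|^{-1}\omega)\ge1-2\alpha .
\end{equation}

\section{Extractors and finite dimensional side information}\label{matrix}

\subsection{$H_{min}$ and a transfer principle}
We begin by turning an extractor for sources of very high entropy into one with optimal parameters. The long seed of the former is generated from the source and becomes part of the output, as in block-source extraction \cite{NZ,GW}. The set of inputs is then thinned at random.

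\begin{prop}\label{transfer}
Let $\eps,d,k$ be given by \eqref{par}, with $k\le n$. Let $\Phi:W\times Y\to Z$ be a map of finite sets with $|Y||Z|=2^m$. Suppose that
\begin{equation}\label{hyp}
\Pr_{w\in W}\big[b^\Phi_g(w)>\eps/4\big]\le2^{-2n}\qquad\text{for all }g:Y\times Z\to\{0,1\}.
\end{equation}
Then there are a $(k,\eps)$-extractor $F:\bits n\times\bits d\to\bits m$ and a map $c:\bits n\to W$ such that, whenever $\omega$ certifies $\Phi$ with error $\alpha$, the encoding $\omega\circ c$ certifies $F$ with error $\alpha$.
\end{prop}
\begin{proof}
Write $M=2^m$, $D=2^d\ge4n/\eps^2$ and $K=2^k=4M/\eps^2$. Identify $\bits m$ with $Y\times Z$.

First choose the values $c(x)\in W$ independently and uniformly. For a fixed $g:Y\times Z\to\{0,1\}$, the probability that $b_g^\Phi(c(x))>\eps/4$ for at least $M$ points $x$ is at most $2^{nM}2^{-2nM}$. There are only $2^M$ such functions $g$, and $n\ge2$. Hence we can fix $c$ for which this happens for no $g$. For every set $S$ of size $K$ we then have
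\begin{equation}\label{mean}
\E_{x\in S}\,b^\Phi_g(c(x))\le\frac\eps4+\frac MK\le\frac\eps2 .
\end{equation}
By linearity in $g$, the bound $\eps/2$ holds for all $[0,1]$-valued $g$ as well.

Next choose $y_{x,i}\in Y$ independently and uniformly for $x\in\bits n$ and $i\in\bits d$. Define
\[F(x,i)=\big(y_{x,i},\,\Phi(c(x),y_{x,i})\big).\]
Fix $S$ of size $K$ and $g:\bits d\times\bits m\to\{0,1\}$, and put $\bar g=\E_i\,g(i,\cdot)$. Up to an additive constant, $\E_{x\in S}\,b_g^F(x)$ is an average of $KD$ independent $\{0,1\}$-valued variables. Its expectation is $\E_{x\in S}\,b^\Phi_{\bar g}(c(x))$, which is at most $\eps/2$ by \eqref{mean}. By Hoeffding's inequality, it exceeds $\eps$ with probability at most
\[e^{-KD\eps^2/2}\le e^{-(Kn+DM)}.\]
There are at most $2^{Kn+DM}$ pairs $(S,g)$. By Lemma \ref{sampler}, $F$ is a $(k,\eps)$-extractor with probability greater than $1/2$.

Finally, let $T$ be a test for which $\omega$ certifies $\Phi$, and put $T'_{i,(y,z)}=T_{y,z}$. Every value $F(x,i)$ has the form $(y,\Phi(c(x),y))$, so it is accepted in the state $\omega_{c(x)}$ with probability at least $1-\alpha$. A uniform pair $(y,z)$ is accepted with probability at most $\alpha$.
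\end{proof}

\begin{rem}\label{plain}
If $Z$ is a single point, then \eqref{hyp} is trivial and $F$ is a uniformly random function. We recover the fact that a random function with the parameters \eqref{par} is an extractor with probability greater than $1/2$.
\end{rem}

\subsection{Hidden matchings}
We now construct $\Phi$ from the parities along a random matching, following \cite{GKKRW}. The Fourier estimate in Lemma \ref{classical} is their method. We choose the matching so sparse that a classical adversary learns only $O(t)$ bits about the parities, and then hash those bits away. A much smaller quantum memory will learn more parities than the hashing removes.

Fix integers $t\ge1$ and $100t\le s\le n$, and put
\[\ell=s+8t,\qquad N=\lceil8n\sqrt{\ell/t}\,\rceil .\]
Then $\ell\le2n$ and $2\ell\le N\le9n\sqrt{\ell/t}$. A seed is a pair $y=(\pi,h)$, where $\pi:[2\ell]\to[N]$ is an injection and $h:\mathbb F_2^\ell\to\mathbb F_2^s$ is linear. For $w\in\bits N$ define
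\[u_\pi(w)=\big(w_{\pi(2j-1)}\oplus w_{\pi(2j)}\big)_{j=1}^\ell,\qquad\Phi_0(w,y)=h(u_\pi(w)).\]

\begin{lemma}\label{classical}
$\Phi_0$ is an $(N-2n,2^{-t-3})$-extractor.
\end{lemma}
\begin{proof}
Let $f$ be the density of the source with respect to the uniform measure on $\bits N$, so that $0\le f\le2^{2n}$ and $\E f=1$. The hypercontractive inequality \cite[Chapter 9]{OD} gives, for $0\le\delta\le1$,
\[\sum_{S\subset[N]}\delta^{|S|}\hat f(S)^2\le\|f\|_{1+\delta}^2\le2^{4n\delta}.\]
For $1\le j\le\ell$, take $\delta=j/2n$ to get $\sum_{|S|=2j}\hat f(S)^2\le(4n/j)^{2j}$. Since $\binom N{2j}\ge(N/2j)^{2j}$,
\[\E_{|S|=2j}\,\hat f(S)^2\le(8n/N)^{2j}\le(t/\ell)^j .\]
For $I\subset[\ell]$, let $S_I$ be the union of the pairs of $\pi$ indexed by $I$. When $\pi$ is uniform, $S_I$ is a uniform set of size $2|I|$. By Parseval's identity, the collision probability $\kappa_\pi$ of $u_\pi(w)$ equals $2^{-\ell}\sum_I\hat f(S_I)^2$. Therefore
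\[\E_\pi\kappa_\pi\le2^{-\ell}\sum_{j=0}^\ell\binom\ell j(t/\ell)^j\le2^{-\ell}e^t .\]
The leftover hash lemma bounds the distance of $h(u_\pi(w))$ from uniform, averaged over $h$, by $\frac12(2^s\kappa_\pi)^{1/2}$. By concavity the error is at most $\frac12(2^{-8t}e^t)^{1/2}\le2^{-3t-1}\le2^{-t-3}$.
\end{proof}

The next encoding is a qubit version of the coherent state protocol for hidden matching \cite{AL}.

\begin{lemma}\label{quantum}
There is an encoding of $\bits N$ into at most $1+432\,n\sqrt{t/s}\,\log(s/t)$ qubits which certifies $\Phi_0$ with error $2^{-t-1}$.
\end{lemma}
\begin{proof}
Put $\beta=24t/\ell<1/4$ and
\[\psi_w=\bigotimes_{i=1}^N\big(\sqrt{1-\beta}\,\ket0+(-1)^{w_i}\sqrt\beta\,\ket1\big).\]
Given $y=(\pi,h)$, measure each of the $\ell$ pairs of qubits selected by $\pi$ in the basis
\[\ket{00},\qquad\ket{11},\qquad(\ket{01}\pm\ket{10})/\sqrt2 .\]
Call the last two outcomes conclusive, and read the signs $+$ and $-$ as the parities $0$ and $1$. In the state $\psi_w$, a conclusive outcome always gives the correct parity. The pairs are conclusive independently, each with probability $2\beta(1-\beta)\ge\beta$.

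Let $T_{y,z}$ be the projection onto the following event: at least $12t$ pairs are conclusive, and $z=h(u)$ for some $u\in\mathbb F_2^\ell$ that agrees with all conclusive outcomes. Each outcome accepts at most $2^{\ell-12t}=2^{s-4t}$ values of $z$. Thus
\[\E_z\,T_{y,z}\le2^{-4t}\,1\le2^{-t-1}\,1 .\]
The expected number of conclusive pairs is at least $24t$. By Chernoff's bound, $\psi_w$ accepts $z=\Phi_0(w,y)$ with probability at least $1-e^{-3t}$.

It remains to reduce the dimension. Let $P$ project onto the basis vectors of Hamming weight at most $2\beta N$, and let $\omega_w$ be the pure state of $P\psi_w/\|P\psi_w\|$. Chernoff's bound gives $1-\|P\psi_w\|^2\le e^{-\beta N/3}\le e^{-16t}$. Replacing $\psi_w$ by $\omega_w$ therefore changes any acceptance probability by at most $e^{-8t}$. Since $e^{-3t}+e^{-8t}\le2^{-t-1}$, the test $(PT_{y,z}P)$ shows that $\omega$ certifies $\Phi_0$ with the stated error. Finally,
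\[\log\operatorname{rank}P\le2\beta N\log\frac e{2\beta}\le432\,n\sqrt{t/s}\,\log(s/t).\qedhere\]
\end{proof}

In Proposition \ref{transfer} the seed of $\Phi$ is counted in the output length, so we need to shorten it.

\begin{lemma}\label{seed}
Let $\Phi_0:\bits N\times Y_0\to\bits s$ be any $(k_0,\eta)$-extractor and let $R\ge2N2^{2s}/\eta^2$ be an integer. There are $y_1,\dots,y_R\in Y_0$ such that $(w,i)\mapsto\Phi_0(w,y_i)$ is a $(k_0,2\eta)$-extractor.
\end{lemma}
\begin{proof}
For a distribution $p$ on $\bits N$, put $a_{p,z}(y)=p\{w\mid\Phi_0(w,y)=z\}-2^{-s}$. Choose the $y_i$ independently and uniformly, and let $r_i$ be independent random signs. Symmetrization and the contraction principle \cite[Chapter 11]{BLM} give, for each $z$,
\begin{align*}
\E\sup_p\Big(\frac1R\sum_i|a_{p,z}(y_i)|-\E_y|a_{p,z}(y)|\Big)
&\le\frac2R\,\E\sup_p\sum_ir_i|a_{p,z}(y_i)|\\
&\le\frac2R\,\E\sup_p\sum_ir_i\,a_{p,z}(y_i)\le2\sqrt{2N/R}.
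\end{align*}
In the last step the supremum is attained at one of the $2^N$ point masses, and we used the subgaussian maximal inequality with $|a_{p,z}|\le1$. Sum over $z$ and divide by $2$. For some choice of the $y_i$, the error on every source increases by at most $2^s\sqrt{2N/R}\le\eta$.
\end{proof}

\subsection{Results for optimal extractors}
We can now prove the main theorem.

\begin{theorem}\label{main}
Let $n,m,t$ be positive integers with $500(t+\log n)\le m\le n/2$, and let $\eps,d,k$ be given by \eqref{par}. There are a $(k,\eps)$-extractor $F:\bits n\times\bits d\to\bits m$ and an encoding $\omega$ of $\bits n$ into
\[q\le1100\,n\sqrt{t/m}\,\log(m/t)\]
qubits such that the source $\rho=2^{-n}\omega$ satisfies
\[H_{min}(X|E)_\rho\ge n-q\qquad\text{and}\qquad\err(F,\rho)\ge1-\eps .\]
\end{theorem}
\begin{proof}
Take $s=\lfloor m/5\rfloor$. Then $s\ge\max\{100t,\log n,m/6\}$. By Lemma \ref{classical}, $\Phi_0$ is an $(N-2n,\eta)$-extractor with $\eta=\eps/8$. Since $N\le16n\sqrt s$,
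\[\log\big(2N2^{2s}/\eta^2\big)\le\log n+\tfrac12\log s+2s+2t+11\le4s\le m-s .\]
Lemma \ref{seed} therefore gives an $(N-2n,\eps/4)$-extractor $\Phi$ with $2^{m-s}$ seeds and $s$ output bits. It satisfies \eqref{hyp} by Lemma \ref{sampler}.

Certification is a condition on each seed separately, so the encoding of Lemma \ref{quantum} certifies $\Phi$ with error $\eps/2$. It uses at most the stated number of qubits because $s\ge m/6$. Proposition \ref{transfer} now gives a $(k,\eps)$-extractor $F$, certified with error $\eps/2$ by an encoding on the same Hilbert space. The two conclusions follow from Lemma \ref{leak} and \eqref{attack}.
\end{proof}

\begin{cor}\label{nogo}
For every $\delta\in(0,1)$ there is an integer $J$ with the following property. Whenever $m$ is a multiple of $J$ and $1000\log n\le m\le n/2$, some extractor with the parameters \eqref{par} and $\eps=2^{-m/J}$ has error at least $1-\eps$ on a finite dimensional source of conditional min-entropy at least $(1-\delta)n$.

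In particular, for any $c>0$, it is false that every $(k,\eps)$-extractor is quantum-proof with error $2^{o(m)}\eps^c$ at an entropy threshold polynomial in $k$, $d$ and $\log(1/\eps)$.
\end{cor}
\begin{proof}
Choose $J\ge1000$ with $1100J^{-1/2}\log J\le\delta$, and apply Theorem \ref{main} with $t=m/J$. For the last assertion take $m=J\lceil\log n\rceil$ and let $n\to\infty$. Then $k$, $d$ and $\log(1/\eps)$ are $O(\log n)$, and $2^{o(m)}\eps^c\to0$.
\end{proof}

\begin{rem}
The test $T'$ in Proposition \ref{transfer} does not depend on the seed $i$. The attack therefore succeeds even when the seed is kept secret.
\end{rem}

\section{Random functions and group von Neumann algebras}\label{groups}

We say that $F:X\times Y\to Z$ has \emph{agreement at most $a$} if, for any $x\ne x'$, the equality $F(x,y)=F(x',y)$ holds for at most $a$ seeds $y$. In this section we show that small agreement by itself permits an attack. Our encodings resemble Watrous's subgroup states \cite{Wat}. Small cancellation has been used to construct operator strategies for nonlocal games by Slofstra and Zhang \cite{SZ}.

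Let us recall the graphical small cancellation theorem of Gromov \cite{Gro}, in the form proved by Ollivier \cite[Theorem 1]{Oll}. Let $\Theta$ be a finite graph, possibly disconnected, whose edges are oriented and labelled by elements of a finite set $\mathcal S$. An edge traversed backwards reads the inverse of its label. The labelling is \emph{reduced} if non-backtracking paths read reduced words. A \emph{piece} is a word read on two distinct non-backtracking paths. Put
\[G(\Theta)=\langle\,\mathcal S\mid\text{words read on closed paths of }\Theta\,\rangle .\]

\noindent{\bf Theorem (\cite{Gro,Oll}).} \emph{Suppose that the labelling is reduced, that $\Theta$ has girth $\gamma$, and that every piece has length less than $\gamma/6$. Then $G(\Theta)$ is hyperbolic, and no nonempty reduced word of length less than $\gamma$ is trivial in $G(\Theta)$.}
\medskip

Generators that do not occur in $\Theta$ only contribute a free factor. If $\Theta$ is a forest, the group is free and the conclusion is immediate. We first construct the graph to which the theorem will be applied.

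\begin{lemma}\label{graph}
Let $a,d\ge1$ be integers and $L=4ad$. There is a finite graph $\Gamma$ with vertex set $V$, whose edges are partitioned into matchings $E_y$ indexed by colours $y\in\bits d$, such that
\begin{enumerate}
\item[i)] $\Gamma$ has no cycle of length at most $6L$;
\item[ii)] every non-backtracking path of length $L$ uses more than $a$ colours;
\item[iii)] $|E_y|\ge|V|/8a$ for every $y$;
\item[iv)] $\log|V|\le30ad^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D=2^d$. By the theorem of Erd\H os and Sachs \cite{ES}, there is a $D$-regular graph of girth greater than $6L$ with at most $4D^{6L+1}$ vertices. Its bipartite double cover has $v\le8D^{6L+1}$ vertices and satisfies i). By K\"onig's theorem, the edges of the cover split into $D$ perfect matchings, which we use as colours.

Keep each edge independently with probability $1/2a$. Before this step, at most $vD^aa^L$ non-backtracking paths of length $L$ use at most $a$ colours. Each has $L$ distinct edges, so it survives with probability $(2a)^{-L}$. Delete one edge from every such path that survives. The resulting graph satisfies i) and ii), and its expected number of edges is at least
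\[\frac{vD}{4a}-vD^a2^{-L}\ge\frac{vD}{8a},\]
because $2^L\ge8aD^a$. Fix an outcome with at least this many edges.

Let $\Gamma$ be the disjoint union of $D$ copies of that outcome, with the colours shifted cyclically from one copy to the next. Then $|V|=vD$, and each colour occurs on at least $vD/8a$ edges. Finally, $\log|V|\le3+(6L+2)d\le30ad^2$.
\end{proof}

\begin{theorem}\label{agree}
Let $a,d,t\ge1$ be integers, and suppose that $F:\bits n\times\bits d\to\bits m$ has agreement at most $a$. Then $F$ is certified with error $2^{-t}+2^{-m}$ by an encoding over a finite von Neumann algebra whose leakage is at most $240a^2d^2t$.
\end{theorem}
\begin{proof}
Take $\Gamma$ from Lemma \ref{graph} and orient its edges. Introduce a generator $s_{e,z}$ for each edge $e$ and each $z\in\bits m$. For $x\in\bits n$, let $\Gamma_x$ be a copy of $\Gamma$ in which $e\in E_y$ is labelled by $s_{e,F(x,y)}$. Put $\Theta=\bigsqcup_x\Gamma_x$ and $G=G(\Theta)$.

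No label occurs twice in $\Gamma_x$, so the labelling is reduced. A nonempty word read in $\Theta$ determines the underlying path in $\Gamma$. A piece must therefore be read along the same path in two different copies $\Gamma_x$ and $\Gamma_{x'}$. Then $F(x,y)=F(x',y)$ for every colour $y$ on that path, so the path uses at most $a$ colours. By Lemma \ref{graph} ii), its length is less than $L$. The small cancellation theorem now applies and gives
\begin{equation}\label{distinct}
s_{e,z}\ne s_{e,z'}\quad\text{in }G\qquad\text{whenever }z\ne z'.
\end{equation}

Choose a base vertex in each component of $\Gamma$. Let $f_x(v)\in G$ be the element read in $\Gamma_x$ along a path from the base vertex to $v$. This is well defined because closed paths read relations. For an edge $e\in E_y$ from $v$ to $v'$,
\begin{equation}\label{cocycle}
f_x(v)^{-1}f_x(v')=s_{e,F(x,y)} .
\end{equation}

Let $\lambda$ be the left regular representation of $G$, let $L(G)$ be the group von Neumann algebra, and let $\tau_G$ be its canonical trace. Put $\M=M_{|V|}\otimes L(G)$ with $\tau=\operatorname{Tr}\otimes\tau_G$, and write $\mathsf e_{vv'}$ for the matrix units. Define
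\[\omega_x=\frac1{|V|}\sum_{v,v'\in V}\mathsf e_{vv'}\otimes\lambda\big(f_x(v)^{-1}f_x(v')\big).\]
This is a projection of trace $1$. By Lemma \ref{leak} iv), $\Lambda(\omega)\le\log|V|\le30ad^2$. Since $E_y$ is a matching, the operator
\[Q_{y,z}=\frac12\sum_{e=(v,v')\in E_y}\Big((\mathsf e_{vv}+\mathsf e_{v'v'})\otimes1-\mathsf e_{vv'}\otimes\lambda(s_{e,z})-\mathsf e_{v'v}\otimes\lambda(s_{e,z})^*\Big)\]
is also a projection. By \eqref{cocycle} and \eqref{distinct},
\[\tau(\omega_xQ_{y,z})=\frac1{|V|}\sum_{e\in E_y}\Big(1-\tau_G\big(\lambda(s_{e,F(x,y)}^{-1}s_{e,z})\big)\Big)
=\begin{cases}0,&z=F(x,y),\\ |E_y|/|V|,&z\ne F(x,y).\end{cases}\]

Take $R=8at$, and use the encoding $(\omega_x^{\otimes R})_x$ with the test $T_{y,z}=(1-Q_{y,z})^{\otimes R}$. The value $z=F(x,y)$ is accepted with certainty. Every other value is accepted with probability at most $(1-1/8a)^R\le2^{-t}$. By Lemma \ref{leak} ii) and iii), the leakage is at most $30ad^2R$.
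\end{proof}

\begin{cor}\label{random}
Let $10\le m\le n$ and $1\le d\le m/2$. With probability at least $1-2^{-n}$, a uniformly random $F:\bits n\times\bits d\to\bits m$ has agreement at most $\lfloor6n/m\rfloor$. In that case $\err(F,\rho)\ge0.99$ for a source $\rho$ over a finite von Neumann algebra with
\[H_{min}(X|E)_\rho\ge n-10^5(nd/m)^2 .\]
\end{cor}
\begin{proof}
Put $a=\lfloor6n/m\rfloor$. Two given inputs agree on more than $a$ seeds with probability at most $2^{(d-m)(a+1)}\le2^{-3n}$, and there are fewer than $2^{2n}$ pairs. Now apply Theorem \ref{agree} with $t=10$, together with \eqref{attack} and Lemma \ref{leak} i).
\end{proof}

\begin{rem}\label{embed}
Suppose that $L(G)$ embeds into a tracial ultraproduct of matrix algebras, as happens when $G$ is residually finite. Then so does $\M^{\otimes R}$ with its normalized trace. Lifting the finitely many projections $\omega_x^{\otimes R}$ and $T_{y,z}$ to matrix projections gives finite dimensional attacks, with the same bounds up to an arbitrarily small loss. We do not know whether these groups have this property. It follows that a proof that random extractors with $m=\Omega(n)$ and $d=O(\log n)$ are quantum-proof at entropy $0.99n$, with error at most $1/2$, would produce a hyperbolic group that is not hyperlinear.
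\end{rem}

\section{Separation and the entropy threshold}\label{threshold}

We finish with the deficiency that every extractor tolerates. The proof repeatedly separates a convex set of density operators by the given tests. It adapts the classical simulation of quantum messages due to Aaronson \cite{Aar}, in the relative entropy form of Klauck and Podder \cite{KP}.

Let $S(\cdot\|\cdot)$ be the relative entropy, taken with natural logarithms. We use three standard facts about density operators \cite[Chapter 5]{OP}. First, $\omega\le\mu\sigma$ implies $S(\omega\|\sigma)\le\ln\mu$. Second, Pinsker's inequality states that $S(\omega\|\sigma)\ge\frac12\|\omega-\sigma\|_1^2$. Third, for $\bar\omega=(\omega+\omega')/2$, Donald's identity states that
\[S(\omega\|\sigma)+S(\omega'\|\sigma)=2S(\bar\omega\|\sigma)+S(\omega\|\bar\omega)+S(\omega'\|\bar\omega).\]
The last two facts give
\begin{equation}\label{convex}
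S(\omega\|\sigma)+S(\omega'\|\sigma)\ge2S(\bar\omega\|\sigma)+\tfrac14\|\omega-\omega'\|_1^2 .
\end{equation}

\begin{theorem}\label{positive}
Let $F:\bits n\times\bits d\to\bits m$ be a $(k,\eps)$-extractor. Let $0<\eta<1$ and $r\ge0$ satisfy
\[r+\log(2/\eta)\le\frac{\eta^2(n-k)}{m+d+3}.\]
Then $\err(F,\rho)\le\eps+4\eta$ for every source $\rho$ over a semifinite von Neumann algebra with $H_{min}(X|E)_\rho\ge n-r$.
\end{theorem}
\begin{proof}
By \eqref{norm}, there is a density operator $\sigma$ with $\rho_x=p_x\omega_x\le2^{r+1-n}\sigma$ for all $x$. In particular, $p_x\le2^{r+1-n}$. Put $r'=r+\log(2/\eta)$, and let $\mathcal K$ be the convex set of density operators $\omega\le2^{r'}\sigma$. The set $X_0=\{x\mid p_x\ge\eta2^{-n}\}$ has mass at least $1-\eta$, and $\omega_x\in\mathcal K$ for $x\in X_0$.

Fix a test $T$. We build a tree of nonempty convex sets with root $\mathcal K$. At a node $C$, put $h(C)=\inf_{\omega\in C}S(\omega\|\sigma)$ and choose $\omega_C\in C$ with $S(\omega_C\|\sigma)\le h(C)+\eta^2/8$. The children of $C$ are the nonempty sets of the form
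\[\{\omega\in C\mid\pm\tau((\omega-\omega_C)T_{y,z})>\eta\}.\]
There are at most $2^{m+d+1}$ of them. If $\omega$ belongs to a child $C'$, then $\|\omega-\omega_C\|_1\ge2\eta$. By \eqref{convex} and the convexity of $C$,
\[h(C')\ge h(C)+\tfrac78\eta^2 .\]
Since $0\le h\le r'\ln2$, the tree has depth at most $r'/\eta^2$. It therefore has at most $2^{(m+d+2)r'/\eta^2}$ nodes.

For a node $C$, put $g_C(y,z)=\tau(\omega_CT_{y,z})$. Call $x$ exceptional if $b^F_{g_C}(x)>\eps$ for some node $C$. By Lemma \ref{sampler} and the hypothesis on $r$, the exceptional points have mass at most
\[2^{(m+d+2)r'/\eta^2}\,2^k\,2^{r+1-n}\le\eta .\]
For $x\in X_0$, descend the tree for as long as $\omega_x$ belongs to a child. We stop at a node $C$ with $|g_x-g_C|\le\eta$ pointwise, where $g_x$ is as in \eqref{dual}. If $x$ is not exceptional, then $b^F_{g_x}(x)\le\eps+2\eta$. The remaining points have total mass at most $2\eta$ and bias at most $1$. The assertion follows from \eqref{dual}.
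\end{proof}

For fixed $\eps$, take the parameters \eqref{par} with $4\log n\le m\le n/2$, and put $\eta=\eps/4$. The error then stays below $2\eps$ up to a deficiency $cn/m-O(1)$, where the constants depend only on $\eps$. Combining Sections \ref{matrix} and \ref{groups} shows that this is nearly sharp.

\begin{prop}\label{sharp}
Fix $t\ge1$. For all sufficiently large $n$ and all $m$ with $4\log n\le m\le n/2$, some extractor with the parameters \eqref{par} has error at least $1-\eps$ on a source over a finite von Neumann algebra with
\[H_{min}(X|E)\ge n-C_t\,\frac nm\log^2m ,\]
where $C_t$ depends only on $t$.
\end{prop}
\begin{proof}
Let $B$ be the least power of $2$ with $B\ge16n/(\eps m)$. Put
\[d_0=\lceil\log4m\rceil+2t+8,\qquad m_0=m-d_0-\log B .\]
For large $n$ we have $m_0\ge m/2\ge2d_0$. By Remark \ref{plain} and Corollary \ref{random}, there is a $(2m,\eps/8)$-extractor $F_0:\bits{4m}\times\bits{d_0}\to\bits{m_0}$ with agreement at most $48$. By Theorem \ref{agree}, it is certified with error $\eps/2$ by an encoding $\omega$ of leakage $O_t(\log^2m)$.

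On $W=(\bits{4m})^B$, with seeds $(j,y)\in[B]\times\bits{d_0}$, define
\[\Phi\big((x_1,\dots,x_B),(j,y)\big)=F_0(x_j,y).\]
For a scalar test $g$, write $g_j(y,z)=g((j,y),z)$. Then $b^\Phi_g(x_1,\dots,x_B)=\E_j\,b^{F_0}_{g_j}(x_j)$. For a uniform point of $W$, the events $b^{F_0}_{g_j}(x_j)>\eps/8$ are independent, and each has probability at most $2^{-2m}$ by Lemma \ref{sampler}. If $b_g^\Phi>\eps/4$, at least $J=\eps B/8$ of them occur. For large $n$, this has probability at most
\[\binom BJ2^{-2mJ}\le(8e/\eps)^J2^{-2mJ}\le2^{-mJ}\le2^{-2n}.\]
Thus $\Phi$ satisfies \eqref{hyp}. The encoding $\omega_{x_1}\otimes\dots\otimes\omega_{x_B}$ certifies $\Phi$ with error $\eps/2$ by testing the $j$-th factor, and its leakage is at most $B\Lambda(\omega)$. Proposition \ref{transfer}, Lemma \ref{leak} and \eqref{attack} complete the proof.
\end{proof}

\end{document}
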